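# A UNIVERSAL POLYNOMIAL BOUND ON PACHNER MOVES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a single polynomial bounds the number of Pachner moves needed to connect any two triangulations of any closed orientable 3-manifold. The moves are obtained from the Ricci flow with surgery.

## 1. INTRODUCTION

A triangulation of a closed 3-manifold is a finite set of tetrahedra whose faces are glued in pairs. It need not be combinatorial. It can be changed locally as follows.

**Definition.** Divide the five facets of a 4-simplex into two non-empty sets. A *Pachner move* takes distinct tetrahedra that are glued like the first set and puts the second set in their place.

**Theorem 1.1 (Pachner [Pa], Moise).** *Two triangulations of the same closed 3-manifold are related, up to isomorphism, by finitely many Pachner moves.*

Our main result bounds the number of moves.

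**Theorem 1.2.** *There are constants $a$ and $b$ with the following property. Let $M$ be any closed connected orientable 3-manifold, and let $T$ and $T'$ be triangulations of $M$ with $t$ and $t'$ tetrahedra. Then at most $a(t+t')^b$ Pachner moves turn $T$ into a triangulation isomorphic to $T'$.*

The constants do not depend on $M$. They come partly from compactness arguments, and we do not compute them. Non-orientable manifolds and manifolds with boundary are not treated.

For $S^3$, Mijatović [M1] proved a bound of the form $2^{O(t^2)}$, and King [Ki] obtained a similar one. Mijatović also treated many Seifert fibred and Haken manifolds [M2, M3], the latter with towers of exponentials. Kalelkar and Phanse [KP] gave bounds for geometric triangulations in terms of geometric data. Burton's experiments [Bu] suggest that far fewer moves are needed. For the analogous question about Reidemeister moves, Lackenby [La] found a polynomial for each link type.

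Proposition 1.3 of [M1] turns any computable bound on Pachner moves into a recognition algorithm. By Theorem 1.2, this algorithm decides homeomorphism of all closed orientable 3-manifolds in time exponential in a polynomial of the input, and the moves form a certificate of polynomial length. Kuperberg's bound for this problem [Ku] is a tower of exponentials of bounded height.

The proof does not use normal surfaces to find the moves. Its main inputs are Perelman's estimates [Pe], Waldhausen's classification of graph manifolds [Wa], and a stability theorem of Hamenstädt and Jäckel [HJ].

Throughout, $C$ and $c$ denote positive universal constants, which may change from line to line. The word *bounded* and the symbols $O(\cdot)$ and $\operatorname{poly}(\cdot)$ also refer to universal constants. Manifolds are oriented and may be disconnected.

## 2. RICCI FLOW

Let $g_0$ be a metric on $M$ which is normalized in Perelman's sense, has bounded curvature derivatives, and has volume at most $n$. We may assume that $n$ is large. For a large universal constant $\Lambda$, let $\tilde g(\tau)$ be a Ricci flow with surgery starting at $\Lambda^2g_0$. Put
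$$g(s)=\frac{\tilde g(\tau)}{\Lambda^2+4\tau},\qquad e^{4s}=1+\frac{4\tau}{\Lambda^2},\qquad h=\operatorname{Ric}+2g,\qquad u=\operatorname{scal}+6 .$$
Then
$$\partial_sg=-2h,\qquad (\partial_s-\Delta)u=2|h|^2-4u. \tag{1}$$

For a universal $s_0>0$, the flow is smooth and has bounded geometry on $[0,s_0]$. A *slice* is the manifold at a time $s\ge s_0$, with the metric $g(s)$. Because $\Lambda$ is large, every slice corresponds to a large time $\tau$, where Perelman's long-time estimates apply. The surgery parameter may be any sufficiently small positive function of time. We choose it last, and refer to this choice by saying that the surgery is *fine*.

Let $r(x)$ be the supremum of the $\rho\le1$ such that $|\sec|\le\rho^{-2}$ and $\operatorname{inj}\ge\rho$ throughout $B(x,\rho)$. This function is 1-Lipschitz, and it is continuous under smooth convergence. Derivative bounds and closeness of metrics always refer to a fixed large number of derivatives.

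**Theorem 2.1 (Perelman).** *The slices have the following properties.*

(a) *We have $u\ge0$ and $|\operatorname{Rm}|\le C(1+u)$. Surgeries decrease volume. Topologically, they cut along spheres, cap off, and discard connected sums of spherical space forms and copies of $S^2\times S^1$.*

(b) *For every $w>0$ there is $K$ such that the following holds once $\Lambda\ge K$. Suppose that $\rho\le1/K$, and that $B(x,\rho)$ has $\sec\ge-\rho^{-2}$ and volume at least $w\rho^3$. Then $\sec\ge-(2\rho)^{-2}$ on $B(x,2\rho)$, and $|\nabla^k\operatorname{Rm}|\le K\rho^{-2-k}$ on $B(x,\rho)$. If the surgery is fine relative to $\rho$, the last bounds also hold for the preceding time $\rho^2/K$, during which no surgery meets the ball.*

(c) *We have $r\ge\kappa(s)(1+u)^{-1/2}$, where $\kappa$ is a positive decreasing function independent of the surgery parameter.*

(d) *For fixed $\rho>0$ and $s\to\infty$, the set $\{r\ge\rho\}$ lies in an embedded copy of the truncated hyperbolic pieces of the geometric decomposition of $M$. The truncations exhaust these pieces, and $g(s)$ converges on them to the hyperbolic metric.*

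See [Pe, §§4–7] and [KL1]. Part (b) is [Ba, Corollary 3.3], and (c) follows from the non-collapsing and canonical neighbourhood theorems [Ba, §2.2]. No rate is claimed in (d). By (1) and (a), every slice has volume at most $n$, and
$$\int_0^\infty\!\!\int u\;d\!\operatorname{vol}\,ds\le n. \tag{2}$$

**Lemma 2.2.** *For every $A$ there is $K$ such that, if $\Lambda\ge K$ and $\rho\le\min(r(x,s),1/K)$, then $\sec\ge-(A\rho)^{-2}$ and $|\nabla^k\operatorname{Rm}|\le K\rho^{-2-k}$ on $B(x,A\rho)$. For fine surgery, the last bounds hold on $[s-\rho^2/K,\,s+\rho^2/K]$, and no surgery meets the ball in this time.*

**Proof.** Everything except the claim about later times follows by applying (b) repeatedly. Let $s'>s$ be the first time at which $r(x,s')=\rho/2$. A fine surgery cannot reach $x$ before then. If $s'-s\ll\rho^2$, the backward bounds at $(x,s')$ make $g(s)$ and $g(s')$ close on $B(x,10\rho)$, which contradicts $r(x,s)\ge\rho$. So we can apply the backward bounds at a time later than $s$ by a definite multiple of $\rho^2$. $\square$

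A *model* is a pointed limit of slices $(M_i,\,r(x_i)^{-2}g_i,\,x_i)$ with $r(x_i)\to0$ and $\Lambda_i\to\infty$. In models, $r$ is defined without the restriction $\rho\le1$.

By Lemma 2.2, such limits exist after passing to a subsequence, and they are complete with $\sec\ge0$. By diagonal arguments, the family of models is compact, and it is closed under changing the base point and rescaling.

A point $x$ is *$\delta$-close* to a model if, after rescaling so that $r(x)=1$, the metrics are $\delta$-close on the ball of radius $1/\delta$ for $r^{-2}g$. Given $\delta$, every point with small enough $r$ is $\delta$-close to a model, provided that $\Lambda$ is large. We call $x$ *$\delta$-split* if it is $\delta$-close to a model of the form $\Sigma\times\mathbb R$, and *$\delta$-circular* if it is $\delta$-close to the flat $\mathbb R^2\times S^1$.

**Lemma 2.3.** *Let $\delta>0$. In any model, all points outside a compact set are $\delta$-split. In a model $\Sigma\times\mathbb R$, all points of $\Sigma$ outside a compact set are $\delta$-circular.*

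**Proof.** A model cannot have Euclidean volume growth. Otherwise (b), applied to large balls, would make it flat. It would then be $\mathbb R^3$, contradicting $r(x)=1$.

Hence $d(x,y_i)/r(y_i)\to\infty$ whenever $y_i\to\infty$. By the usual consequence of Toponogov's theorem, every rescaled limit at the $y_i$ contains a line and splits. Applying this to $\Sigma$ gives a second line. $\square$

## 3. OUTLINE OF THE PROOF

The thick part of a slice has a triangulation with $O(n)$ tetrahedra, and its complement is a graph manifold. By (2), the thick part is almost hyperbolic outside a set of times of polynomial length. Rigidity will let us jump over the remaining times.

We shall have no bound on the complexity of the graph manifolds. We therefore record only how they are glued to the thick parts, and later replace them by simpler ones. Here is the language for doing so.

A *sphere move* either cuts a manifold along a 2-sphere and caps off, or deletes an $S^3$ component. Write $X\sim X'$ if $X$ and $X'$ are related by sphere moves, their inverses, and orientation-preserving homeomorphisms relative to the boundary. A closed manifold $W$ is *admissible* if $W\sim M$ and $b_1(W)\le b_1(M)$. Sphere moves preserve admissibility.

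The *blocks* are the solid torus $V$ and the product $P$ of a pair of pants with a circle. Their boundary tori are identified with $\mathbb R^2/\mathbb Z^2$. A *diagram* is a finite graph whose vertices are blocks and *terminals*, the latter standing for parametrized boundary tori. Its edges pair off all the tori and are labelled by gluing matrices in $GL_2(\mathbb Z)$.

A *graph manifold* is a manifold that is given by a diagram once its boundary spheres are capped. This class is closed under $\sim$, under gluing along tori, and under cutting along incompressible tori [Wa], [Ma, §2.4].

Fix a triangulation of the torus. Extend it over $V$, over $P$, and over the mapping cylinders of a finite set of generators of $GL_2(\mathbb Z)$. A diagram whose labels are written as words is then triangulated. Its *size* is its number of vertices plus the total length of these words.

**Definition.** A *chain of size $m$* is a sequence of pairs $(N_i,G_i)$, $0\le i\le k\le m$, with the following properties.

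1. $N_i$ is triangulated with at most $m$ tetrahedra, and its boundary consists of copies of the fixed torus. $G_i$ is a diagram with the same boundary, and $N_i\cup G_i$ is admissible.
2. Any two consecutive pairs can be named $(N^-,G^-)$ and $(N^+,G^+)$ so that the following holds for some diagram $Z$ of size at most $m$. At most $m$ Pachner moves and sphere moves turn $N^+$ into $N^-\cup Z$, and $G^-\sim Z\cup G^+$.

We allow $Z$ to be empty, and require each of its components to contain a block. There is no restriction on the size of $G_i$. Theorem 1.2 is the combination of the next two statements.

**Proposition 3.1.** *There is a chain of size $\operatorname{poly}(t+t')$ from $(T,\emptyset)$ to $(T',\emptyset)$.*

**Proposition 3.2.** *If a chain of size $m$ joins $(T,\emptyset)$ to $(T',\emptyset)$, then $\operatorname{poly}(m)$ Pachner moves join $T$ to $T'$.*

Section 4 collects elementary facts about moves. Sections 5 and 6 provide the ingredients for Proposition 3.1, and section 7 those for Proposition 3.2.

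## 4. PACHNER MOVES AND BOUNDED REPLACEMENTS

Two triangulations of a compact 3-manifold that agree on the boundary are related by Pachner moves in the interior [Ca]. There are only finitely many triangulations of bounded size. So it costs $O(1)$ moves to exchange a triangulated submanifold of bounded size for another of bounded size that is homeomorphic to it relative to the boundary. We call this a *bounded replacement*. Identifications on the boundary of the submanifold do no harm.

For example, take a triangulation with bounded vertex degrees and divide each simplex into boundedly many. This costs linearly many moves: subdivide the edges, then the triangles, then the tetrahedra, keeping the higher simplices coned. Barycentric subdivision of an arbitrary triangulation costs polynomially many moves [M1, §5].

**Lemma 4.1.** *Any triangulation with $t$ tetrahedra can be made combinatorial and of bounded degree by $\operatorname{poly}(t)$ Pachner moves.*

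**Proof.** Two barycentric subdivisions make it combinatorial. The third consists of the coned cells of the dual decomposition. A two-dimensional Pachner move in a dual 2-cell, suspended between the adjacent cone points, is a bounded replacement. So we can retriangulate each dual 2-cell as a zigzag strip. The boundary $S$ of each dual 3-cell then has bounded degree, and it remains to replace the cone on $S$.

Shell $S$, and let $S_j$ be obtained by replacing the first $j$ triangles with a zigzag strip. The next triangle adds or removes a vertex on one side of the strip. Push this defect to the end of the strip, one rung at a time, to reach $S_{j+1}$. Thus $O(|S|^2)$ retriangulations of bounded discs join $S$ to a sphere of bounded size, and all degrees stay bounded.

Start with the cone on that sphere and run through the changes backwards. For each one attach a bounded ball, followed by a product layer over the whole boundary. The result is a ball of bounded degree with boundary $S$.

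A product layer can be built by raising one vertex at a time. So our ball comes from a cone by attaching polynomially many bounded balls along discs. As in [M1, §4], each in turn is absorbed into the cone by a bounded replacement. Two further subdivisions make the result combinatorial. $\square$

In a triangulated manifold, a sphere move means replacing a fixed triangulated $S^2\times I$, called a *tube*, by two tetrahedra, or deleting a component $\partial\Delta^4$.

**Lemma 4.2.** *Suppose that $T$ and $T'$ are joined through admissible manifolds by $m\ge t$ Pachner moves, sphere moves and inverse sphere moves. Then they are joined by $\operatorname{poly}(m)$ Pachner moves.*

**Proof.** For each intermediate manifold $W$, attach tubes to $W\sqcup S^3$, respecting orientations, so that the result is connected and has first Betti number $b_1(M)$. This is possible by admissibility, and it takes $O(m)$ tubes. We make room for their feet by (1–4) moves.

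Moving a foot to an adjacent tetrahedron is a bounded replacement. Such slides bring any arrangement to the one in which each component of $W$ is joined to the extra $S^3$ by one tube, and all other tubes have both feet on that $S^3$. So any two arrangements differ by $\operatorname{poly}(m)$ moves.

A Pachner move on $W$ can be made after sliding the feet out of the way. Cutting along a sphere merely regards a tube of $W$ as one of the attached tubes. An $S^3$ component carrying one foot is removed by a bounded replacement. $\square$

We also need smooth triangulations of slices. Call a smooth object *uniform* if, at the local scale $r$, its derivatives are bounded and its angles, separations and non-degeneracy are bounded below. For triangulations, we also require bounded degree. A uniform triangulation has $O(n)$ simplices meeting $\{r\ge c\}$.

Whitehead's existence, extension and uniqueness theorems [Mu, §10] are proved one chart at a time. In bounded geometry the charts can be treated in boundedly many rounds, the data in a chart range over a precompact family, and each step is stable under perturbation. This gives their standard uniform versions (compare [CMS], [Bo]):

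- A uniform 2-complex is a subcomplex of a uniform triangulation. The triangulation may be prescribed on sets a definite distance apart, after shrinking these slightly.
- Two uniform triangulations that agree near the boundary have isomorphic subdivisions, trivial on the boundary, with boundedly many simplices in each simplex. They therefore differ by linearly many Pachner moves.

Conversely, a combinatorial 3-manifold is smoothed skeleton by skeleton without obstruction. If it has bounded degree, there are finitely many local types, and we can make the same choices for the same types. So it is a uniform triangulation for a metric $g_0$ as in section 2, whose volume is linear in the number of tetrahedra.

## 5. THE THIN PART

We need a local form of the theorem that collapsed 3-manifolds are graph manifolds. The stratification below follows [SY], [MT] and [KL2]. The argument is shorter here because our models are smooth and form a compact family. In this section, distances are measured in $r^{-2}g$.

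**Definition.** A *decomposition* of a slice is a uniform triangulation together with a two-dimensional subcomplex $Y$ satisfying the following conditions, where $r_0$ is a universal constant.

1. $Y$ is a union of *faces* of bounded diameter, which are spheres, tori, discs and annuli. They meet only along whole boundary circles, at most three along each circle.
2. Call the closures of the components of the complement of $Y$ *pieces*. Every piece that meets $\{r\le r_0\}$ is a graph manifold of bounded diameter.

Any union of pieces is a submanifold. Each of its boundary components is a closed face, a cycle of annuli, or a row of annuli ending in two discs, and so is a torus or a sphere.

A union of pieces that are graph manifolds is again a graph manifold. Indeed, a regular neighbourhood of the union of their boundaries consists of products and of circle bundles with 2-handles attached along fibres. It is glued to the pieces along tori and spheres.

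**Proposition 5.1.** *If $r_0$ is small and $\Lambda$ is large, every slice has a decomposition.*

**Proof.** We work in the set where all points are extremely close to models, and take $r_0$ so small that $\{r\le r_0\}$ is far from its frontier. Fix small constants $\delta\ll\delta'\ll\delta''$.

*Step 1: circles.* A neighbourhood of the $\delta''$-circular points has a uniform circle fibration whose fibres are close to the model circles. To construct it, take the model projections to $\mathbb R^2$ at the points of a net, and colour the net so that charts of one colour are disjoint. Go through the colours, averaging each new projection, with a cut-off, along the fibres already built. The number of colours is independent of $\delta''$, so the errors remain $O(\delta'')$.

Divide the base uniformly into small discs, three at each vertex. Let $S$ be the union of those solid tori over the discs that consist of $\delta$-circular points. Put their boundary annuli into $Y$.

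*Step 2: cross-sections.* In a model $\Sigma\times\mathbb R$, consider the 10-neighbourhood in $\Sigma$ of the points that are not $\delta/2$-circular. By Lemma 2.3 and compactness, its components have diameter less than a universal $R$. Choose $\delta_1$ very small in terms of $R$ and $\delta$.

Near a $\delta_1$-split point $x\notin S$, the component of the complement of $S$ then lies in $\Sigma_1\times\mathbb R$, where $\Sigma_1$ has diameter less than $R$. Average the $\mathbb R$-coordinate along the fibres, using a fixed cut-off which equals 1 within distance 10 of the $\delta'$-circular points. Call the result the *height*.

The point $x$ is near a point that is not $\delta$-circular. So its splitting direction is unique, up to an error tending to zero with $\delta_1$. The heights defined by nearby points therefore agree up to an affine change and such an error.

Take a 1-net in the set of $\delta_1$-split points outside $S$. For each net point $x$, choose a level of the height passing within distance 1 of $x$. Make it uniformly transverse to the annuli and circles in $\partial S$, and uniformly separated from the levels of the other net points within distance $10R$. This is possible because the number of those points is bounded in terms of $R$.

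Remove the interior of $S$ from the level, and add to $Y$ all components that meet $B(x,3R)$. Each of these *cross-sections* projects onto a subsurface of $\Sigma$ bounded by almost geodesic circles. Since $\Sigma$ has non-negative curvature, Gauss–Bonnet shows that its Euler characteristic is non-negative. Thus condition 1 holds.

*Step 3: split pieces.* Let $E$ be the set of points that are not $\delta_1$-split. Let $Q$ be a piece outside $S$ containing a point far from $E$. It lies in some $\Sigma_1\times\mathbb R$ and cannot cross the levels chosen in step 2. So it has bounded diameter.

Choose a compact subsurface $\Sigma_0\subset\Sigma$, bounded by almost geodesic circles, which contains the nearby points that are not $\delta'$-circular and lies within distance 10 of them. Then $\Sigma_0\times\mathbb R$ misses $S$. By Gauss–Bonnet again, the components of $\Sigma_0$ are discs, annuli, spheres or tori.

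After a small perturbation, $\partial\Sigma_0\times\mathbb R$ is a union of fibres. So $Q$ consists of products of components of $\Sigma_0$ with intervals, together with a circle bundle attached along vertical annuli. Hence $Q$ is a graph manifold.

*Step 4: the remaining pieces.* Let $z\in E$. If its model is compact, the component of the slice containing $z$ has bounded diameter and admits non-negative curvature. It is then a graph manifold, and we make it a single piece.

Otherwise the model has one end. By the soul theorem, it is a disc bundle over the soul with a product $F\times[0,\infty)$ attached, where $F$ is a sphere or a torus. The disc bundle is a graph manifold. By Lemma 2.3, we may assume that the part of the product we use is far from $E$.

Take three widely separated levels $F_1,F_2,F_3$, far out in the product. Let $Q_j$ be the union of the pieces meeting the inside of $F_j$. The closure of $Q_3\setminus Q_1$ is a graph manifold by step 3. It lies in the product, so $F_2$ is a sphere or an incompressible torus in it. Cutting along $F_2$ and gluing in the disc bundle shows that $Q_3$ is a graph manifold.

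Choose $R_z$ so that $Q_3\subset B(z,R_z)$ and $E\cap B(z,3R_z)$ lies far inside $F_1$. By compactness of the family of models, finitely many values of $R_z$ suffice. Go through $E$ in order of decreasing $R_z$, selecting $z$ unless it lies in a $Q_3$ already selected. The selected sets are disjoint. Merge each into a single piece, and triangulate. $\square$

We always use decompositions constructed in this way. The construction has boundedly many stages. Each stage either chooses a maximal family of objects subject to local conditions, or extends a uniform cell structure. Consequently, *choices prescribed on two sets that are far apart can be completed, after shrinking these sets by a bounded amount.*

Take $r_0$ so small that $Y$ is empty at time $s_0$. Fix $r_0\gg r_1\gg r_2\gg r_3\gg r_4\gg r_*$, and a very small $\varepsilon_*>0$. The corresponding levels of $r$ are far apart, since $\log r$ is 1-Lipschitz for $r^{-2}g$.

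**Definition.** Two slices, possibly of different flows on $M$, are *adjacent* if there is an orientation-preserving diffeomorphism $\Phi:X\to X'$ between compact submanifolds containing their sets $\{r\ge r_*\}$, with the following properties.

1. $\Phi$ is an isometry up to error $\varepsilon_*$ wherever $r\ge r_*$ or $r\circ\Phi\ge r_*$.
2. The complements of $X$ and $X'$, together with the components discarded so far, are equivalent under $\sim$ relative to $\Phi|\partial X$.

Let $N$ be a union of pieces with $O(n)$ tetrahedra, containing $\{r\ge r_0\}$. We turn it into a pair $(N^*,G)$ as follows.

Mark a vertex on each boundary circle of a face, and join the marked vertices across each annulus by an edge path. Two consecutive annuli of $\partial N$ can be merged into one by attaching a copy of triangle $\times\,S^1$ of bounded size, in which the three marked arcs form a meridian. Merging a row of annuli in this way corresponds to triangulating a polygon. A flip of that triangulation is a bounded replacement, so the order of merging can be changed at a cost of $O(n)$ moves.

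Merge until every boundary component has bounded size. Then cap the spheres, and attach bounded collars ending in the fixed torus. This gives $N^*$.

Let $G$ be a diagram for the capped complement of $N$, together with the discarded components. By Theorem 2.1(a), $N^*\cup G$ is admissible. The *pair of a slice* is obtained by taking for $N$ the union of the pieces that meet $\{r\ge r_1\}$.

**Proposition 5.2.** *The pairs of two adjacent slices are joined by a chain of size $\operatorname{poly}(n)$.*

**Proof.** First consider adding one bounded graph piece $Q$ to $N$. It touches boundedly many faces. Reorder the merging, for both $N$ and $N\cup Q$, so that it begins with the rows of annuli that $Q$ does not touch. Here we also break rows at the circles that either merging leaves until last.

After this common stage, the boundary components touched by $Q$ have bounded size. The part of $(N\cup Q)^*$ beyond them is a graph manifold of bounded size. So boundedly many further Pachner moves and sphere moves give $N^*\cup Z$, where $Z$ is a diagram of bounded size. This is one step of a chain. The same argument compares different choices in the construction of $N^*$.

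Starting from the first slice, add pieces one at a time until we reach the union $N^+$ of all pieces meeting $\{r\ge r_4\}$.

Next, interpolate between $\Phi^*g'$ and $g$ in the region $r_3\ll r\ll r_2$. Points with small $r$ remain close to models. We can therefore complete our choices to a decomposition which agrees with that of the second slice on $\{r\ge r_2\}$, and with that of the first on $\{r\le r_3\}$. Retriangulate $N^+$ accordingly. This costs $O(n)$ moves and does not change $\partial N^+$.

Finally, remove pieces of the new decomposition until we reach the submanifold belonging to the second slice. Its two complements are equivalent by adjacency. $\square$

## 6. THE QUIET INTERVALS

We now study the times at which almost no volume is lost. The constants in Theorem 2.1(b) depend on $w$ in an unknown way, and we need an estimate with polynomial dependence.

Put $v=1+u$. By (1) and Theorem 2.1(a),
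$$|\operatorname{Rm}|+|\partial_sg|\le Cv,\qquad|(\partial_s-\Delta)v|\le Cv^2. \tag{3}$$
These inequalities are invariant under parabolic rescaling. Moser's Harnack inequality therefore applies to $v$ on any parabolic ball where the curvature is bounded at the scale of the ball. Its constant does not depend on the injectivity radius, because we can pull back by the exponential map.

We shall also use a volume estimate. If $B(y,d)$ has constant curvature $0$ or $-1$, the minimal geodesics from $y$ develop onto a convex Dirichlet domain. Contracting this domain towards the lift of a point $p$ bounds the volumes of balls about $p$ from below. In the flat case, with $1/2\le d\le10$ and $\operatorname{vol}B(y,1/2)\ge cw$, we get
$$\operatorname{vol}B(p,\rho)\ge cw\rho^3\quad\text{and}\quad\operatorname{inj}(p)\ge cw\rho\qquad\text{whenever } d(y,p)\le d-\rho. \tag{4}$$
The second inequality follows from the first by [CGT].

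If the curvature is only approximately constant, the identifications are approximate isometries, and the bisectors move by an amount controlled by the error divided by $\operatorname{inj}(y)$. So these estimates persist when the error is below a fixed power of $w$ and $\rho$.

**Lemma 6.1.** *There are constants $C_1$ and $w_0$ such that the following holds for fine surgery. Let $w\le w_0$ and $\beta=w^{C_1}$. Suppose that $\operatorname{vol}B(y,\varepsilon)\ge w\varepsilon^3$, and that $v\le\beta\varepsilon^{-2}$ on $B(y,\varepsilon)\times[s-3\varepsilon^2,s]$. Then $v\le\beta^{1/2}\varepsilon^{-2}$ on $B(y,10\varepsilon)\times[s-3\varepsilon^2,s-\varepsilon^2]$.*

**Proof.** The possible obstruction is an axis with a very small cone angle. We show that a counterexample produces another at a smaller scale. Rescale and shift so that $\varepsilon=1$ and $s=0$.

*Step 1: a short loop.* Put $\rho=\beta^{c_1}$, for a small constant $c_1$, and take $C_1$ so large that $\rho\le w^{10}$. Consider the regions
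$$\Omega_d=\{(x,s):\ d_s(y,x)\le d,\ \ -3\le s\le-d_s(y,x)/10\},\qquad d\le10 .$$
On $\Omega_{1/2}$ we have $v\le\beta$ and $r\ge cw$.

Suppose that $v\le\beta^{1/2}$ and $r\ge\rho$ on $\Omega_d$, and let $(z,s)\in\Omega_d$. Lemma 2.2 lets us use the Harnack inequality on $B(z,2A\rho)$, for a fixed large $A$. Continue towards $y$ along a minimal geodesic, going forward in time through parabolic balls in $\Omega_d$ whose radii grow geometrically. This takes $O(\log(1/\rho))$ steps. Hence, if $c_1$ is small,
$$v\le\rho^{-C}\beta\le\beta^{3/4}\quad\text{on } B(z,A\rho)\text{ at time } s .$$

So $d$ can be increased as long as $r>\rho$ on $\Omega_d$. In a counterexample we must stop, at some $d\le10$, with a point $z$ at distance $d$ from $y$ and $r(z)=\rho$.

The ball $B(z,A\rho)$ is almost flat, so there is a geodesic loop of length $O(\rho)$ at $z$. A bounded power $\gamma$ of it has rotation angle $\theta\le1/100$. This power is non-trivial, since a motion of finite order would have a fixed point nearby.

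*Step 2: its axis.* Identify the ball $\tilde B$ of radius $d$ in $T_yM$ with a Euclidean ball. For times in $[-3,-1]$ the errors are $O(\beta^{1/2})$. Let $\tilde z\in\partial\tilde B$ be the lift of $z$ given by a minimal geodesic.

The loop $\gamma$ can be continued along this geodesic to $y$, where its length must be at least $cw$. Hence $\theta\ge cw$. So its holonomy is a screw motion with translation length $O(\rho)$, whose axis $L$ passes within $O(\rho/w)$ of $\tilde z$.

Let $\sigma$ be a small constant, and take $w_0\ll\sigma$. By (4), $L$ does not enter the concentric ball of radius $d-\sigma/2$. It is therefore almost tangent to $\partial\tilde B$, and stays within $\sigma$ of it along a segment of length $c\sqrt\sigma$.

Let $E$ be the set of points on the sphere of radius $d-\sigma$ that lie within $3\sigma$ of $L$. Its area is at least $c\sigma^{3/2}$.

*Step 3: descent.* In the cylinder over the ball of radius $d-\sigma$, the caloric measure of $E\times[-2,-3/2]$, seen from the centre at time $-1$, is at least $c\sigma^{3/2}$. Since $v>0$ and $v(y,-1)\le\beta$, inequality (3) gives a point $(y',s')$ of this set with $v\le C\sigma^{-3/2}\beta$. Here $C$ is independent of $\sigma$ once $w_0$ is small.

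By the Harnack inequality, the same bound holds on $B(y',\sigma/2)\times[s'-\sigma^2,s'-\sigma^2/4]$. Put $\varepsilon'=\sigma/2$. On this set
$$v\le C\sigma^{1/2}\beta\,\varepsilon'^{-2},$$
and by (4) the volume hypothesis holds with $w'=cw$. Choose $\sigma$ so that $C\sigma^{1/2}\le c^{C_1}$. Then $(y',\varepsilon',w')$ satisfies the hypotheses of the lemma.

It does not satisfy the conclusion. Otherwise we could continue $\gamma$ through a distance at most $6\varepsilon'$ to a point developing onto $L$. There it would be a non-trivial loop of length $O(w^{10})$, contradicting (4) for $B(y',10\varepsilon')$.

We can now repeat the argument, and $w$ decreases geometrically. But at each stage, Theorem 2.1(c) applied at $z$ gives $\rho\ge\kappa$. This is a contradiction after a number of stages that does not depend on the surgery parameter. That parameter can therefore be chosen fine relative to all the scales used. $\square$

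Fix $\mu\ll r_*$, far below the Margulis constant. For a large constant $A$, put $D=A\log n$ and $\eta=e^{-AD}$. Call a time $s\ge s_0+1$ *quiet* if
$$\int_{s-1}^{s+1}\!\!\int u\le n^{-A'},$$
where the constant $A'$ is large in terms of $A$.

**Lemma 6.2.** *If $s$ is quiet and $r(x,s)\ge\mu/10$, then $h$ and its derivatives are at most $\eta$ on $B(x,D)$, and no surgery meets this ball at nearby times.*

**Proof.** Suppose that a parabolic ball of radius $\varepsilon$ has curvature $O(\varepsilon^{-2})$ and volume ratio at least $w$. Shi's estimates and interpolation make $u$ and its derivatives small on a slightly smaller ball. By (1), $h$ and its derivatives are then at most $(\varepsilon w)^{-C}n^{-cA'}$ there.

Together with Lemma 2.2, this shows that a ball of definite size about $x$ is almost hyperbolic and almost static throughout $[s-\frac12,s+\frac12]$.

Put $w=e^{-CD}$ and $\varepsilon^2=w^{C_1}/2$. Suppose that $B(x,d)$ is almost hyperbolic on some time interval, with $d\le D$. By convexity of the Dirichlet domain, every $y\in B(x,d-\varepsilon)$ has $\operatorname{vol}B(y,\varepsilon)\ge w\varepsilon^3$.

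Lemma 6.1 and the first paragraph then show that $B(x,d+\varepsilon)$ is almost hyperbolic, with the same error, on an interval shorter by $O(\varepsilon^2)$. After $D/\varepsilon$ steps we have lost only $O(D\varepsilon)$ in time. Since $w$ and $\varepsilon$ are powers of $n$, up to constants, the error is below $\eta$ when $A'$ is large. $\square$

Next we locate the cusps of a quiet slice. Let $\chi$ be smooth, with negative derivative on $[0,\mu)$, and zero on $[\mu,\infty)$. Where the metric is almost hyperbolic, define
$$f(x)=\sum_\gamma\chi(\operatorname{length}\gamma),$$
summing over the geodesic loops at $x$. Put $H=\{r\ge\mu/10,\ f\le\chi(\mu/2)\}$. On $H$ we have $\operatorname{inj}\ge\mu/4$, so the frontier of $H$ lies in a level set of $f$.

About each point of $H$, the ball of radius 100 carries a hyperbolic metric within $\eta^c$ of $g$. To see this, cover it by boundedly many almost isometric charts in $\mathbb H^3$. The transition maps are close to isometries which satisfy the cocycle equations up to $O(\eta)$. The Łojasiewicz inequality gives an exact solution within $\eta^c$, and a partition of unity adjusts the charts to it.

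By the Margulis lemma, the short loops for this metric have commuting holonomy. Its function $f$ therefore depends locally only on the distance $\rho$ to an axis, or on a horofunction, in which case we put $\rho=\infty$.

At a frontier point with $\rho\ge1$, the gradient of this function is bounded below, and its level surface has constant principal curvatures $\tanh\rho$ and $\coth\rho$. At a frontier point with $\rho\le1$, the adjoining component of the complement of $H$ has bounded diameter.

Put $d_0=D/C_2$, for a large constant $C_2$ chosen before $A$. Call a component $\Sigma$ of the frontier *deep* if some geodesic of length $d_0$ leaves $H$ orthogonally through $\Sigma$ and has no focal point.

**Lemma 6.3.** *A deep component is a torus. It has a collar of definite width which is $n^{-20}$-close to a collar of a horospherical torus in a hyperbolic cusp.*

**Proof.** By Riccati comparison, the principal curvatures at the foot of the geodesic are at most $1+e^{-d_0}$. Along $\Sigma$, their product is within $\eta^c$ of 1, and their sum changes by at most $\eta^c$ per unit length. The surface has bounded geometry and lies in $\{r\ge\mu/10\}$, so its area and diameter are $O(n)$.

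Hence its second fundamental form is everywhere within $e^{-cd_0}$ of the induced metric. By interpolation, this also holds for derivatives. The Gauss curvature $K$ is equally small, so $\Sigma$ is a torus by Gauss–Bonnet.

Solving $\Delta\varphi=K$ gives a flat metric within $\operatorname{poly}(n)e^{-cd_0}$ of the induced one. The normal exponential map gives the collar. Now take $A$ large. $\square$

The following is the case $\alpha=\delta=\frac12$, $b=\frac32$, $\eta=3$ of [HJ, Theorem 2], which extends work of Tian. The integral hypothesis of that theorem follows from the pointwise one stated here.

**Theorem 6.4 (Hamenstädt–Jäckel).** *There are $\varepsilon_0,C>0$ with the following property. Let $X$ be a complete orientable 3-manifold of volume at most $\nu$, where $\nu\ge1$. Suppose that, for some $\varepsilon\le\varepsilon_0$,*
$$|\sec+1|,\ |\nabla\operatorname{Rm}|,\ |\nabla^2\operatorname{Rm}|\ \le\ \varepsilon\,\nu^{-1/2}e^{-3d(x,X_{\rm thick})}$$
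*at every point $x$, where $X_{\rm thick}$ is the Margulis thick part. Then $X$ has a hyperbolic metric within $C\varepsilon^{1/2}$ of the given one in $C^2$.*

**Proposition 6.5.** *If every time in $[s_1,s_2]$ is quiet, then the slices at $s_1$ and $s_2$ are joined by a sequence of $O(n)$ slices in which consecutive terms are adjacent.*

The length of the interval plays no role.

**Proof.** Consider a component $U$ of the complement of $H$ at time $s_1$. If $U$ lies within distance $d_0$ of $H$, add it to $H$. Otherwise $\partial U$ is smooth and strictly convex, so shortest paths in $U$ are geodesics, and every component of $\partial U$ is deep.

We obtain a compact manifold $X_{s_1}$ bounded by $O(n)$ deep tori. By Lemma 6.2, volume comparison and [CGT], the injectivity radius on it is at least $e^{-Cd_0}$.

Follow the boundary tori in time as regular level sets of $f$. This defines $X_s$. Suppose that one of them stops being deep. Then the complementary component behind it, which has convex boundary, lies within distance $d_0$ of it. Add that component to $X_s$, doing so soon enough that the collar estimates still hold up to a factor of two.

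Tori are never created, so this happens $O(n)$ times. Call the intervals between these times *epochs*.

The manifold $X_s$ always contains $\{r\ge\mu\}$. Indeed, by Lemma 6.2 and the Margulis lemma, a point of this set is joined within $\{r\ge\mu/2\}$ to a point with $r\ge2\mu$. The path misses $\partial X_s$, and its endpoint already had $r\ge\mu$ slightly earlier.

Suppose, as is true at first, that $X_s$ lies within distance $D$ of $H$. Then no surgery meets it. Attach exact cusps, interpolating in the collars of Lemma 6.3, to get a complete manifold $\hat X_s$ of volume $O(n)$. Its curvature error is $O(n^{-20})$ in the collars, which lie at bounded distance from the Margulis thick part. Elsewhere on $X_s$ the error is $O(\eta)$.

By Theorem 6.4, $\hat X_s$ is $n^{-5}$-close to a hyperbolic manifold. By Mostow–Prasad rigidity, this hyperbolic manifold is constant during an epoch.

It follows that the systole of $\hat X_s$ changes by a factor of at most $1+O(n^{-5})$ in each epoch. Every added component has injectivity radius at least $e^{-Cd_0}$. So the systole always stays above $\frac12e^{-Cd_0}$, and the Margulis tubes have radius $O(d_0)$. For large $C_2$, this puts $X_s$ within distance $D/2$ of $H$. By continuity, our supposition holds on all of $[s_1,s_2]$.

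Finally, compare the two ends of an epoch. Rigidity gives an almost isometric diffeomorphism between the completed manifolds, homotopic to the identification given by the flow. After mollifying, it is almost isometric in the required number of derivatives on the sets $\{r\ge r_*\}$.

Adjust it in the cusps so that it matches the boundary tori. On these it is homotopic, and hence isotopic, to the identification given by the flow. The complements are equivalent by Theorem 2.1(a). So the two slices are adjacent. $\square$

## 7. GRAPH MANIFOLDS

We use two kinds of moves on diagrams, in the spirit of [Wa] and [Ne].

A *twist* composes the labels at a block with the $k$-th power of a Dehn twist, where $k$ is any integer. The Dehn twist is along a meridian disc of $V$, or along a vertical annulus joining two boundary tori of $P$. In suitable coordinates, it multiplies one or two ends of edges by $J^{\pm k}$, where $J=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

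An *exchange* replaces one subdiagram by another, from a fixed finite list. The two sides are homeomorphic relative to the boundary, or differ by a sphere move. Every component of either side contains a block, except in the exchange of $P\cup V$ for a bare edge. The list will be the one required by Lemma 7.1.

Each of the following *reductions* consists of boundedly many moves.

- **R1.** If the meridian of a $V$ meets the fibre of the adjacent $P$ once, replace $P\cup V$ by an edge. We do not do this when the other two tori of $P$ are glued to each other.
- **R2.** If the meridian is the fibre, replace $P\cup V$ by two solid tori.
- **R3.** Delete a component $V\cup V$ which is $S^3$ or $S^2\times S^1$.

**Lemma 7.1.** *If the diagrams $G\sim G'$ have at most $m$ blocks, they are joined by $\operatorname{poly}(m)$ moves. These consist of reductions, then moves preserving the homeomorphism type, then inverse reductions.*

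**Proof.** After $O(m)$ reductions, both diagrams are reduced. A component of a reduced diagram is an edge, a single $V$, a lens space $V\cup V$, a torus bundle $P\cup V$, or a union of *units*. A unit is a $P$ together with its adjacent solid tori, all of which contain singular fibres.

The tori between units are incompressible. Every component is irreducible and differs from $S^3$. By uniqueness of prime decompositions, the two reduced diagrams are homeomorphic relative to the boundary. We now apply Waldhausen's classification.

For the first three kinds of component, twists and symmetries of $V$ suffice. The monodromy of a torus bundle can be conjugated by inserting a new $P\cup V$ and removing the old one.

For a union of units, the JSJ tori are among the edges. Apart from finitely many flat manifolds, the homeomorphism can be taken to preserve these tori and the Seifert fibrations of the JSJ pieces. Here a unit over a disc with two singular fibres of order two may have to be viewed as fibred over a Möbius band.

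In each Seifert piece, twists make the labels between $P$ blocks bounded, at the expense of its outer labels and those at its solid tori. We insert a $P\cup V$, if necessary, to carry the Euler number. What remains is a decomposition of a base surface into pants and Möbius bands.

Up to a homeomorphism fixing the boundary, any two such decompositions differ by $O(m^2)$ changes of bounded size, as one sees by bringing the dual trivalent graph to a standard form. These changes lift to exchanges. After them, the labels differ only by twists and symmetries of blocks.

The same argument relates the two descriptions of a circle bundle over the Klein bottle. For the flat manifolds, we add finitely many exchanges to the list. $\square$

**Lemma 7.2.** *In a chain of size $m$ from $(T,\emptyset)$ to $(T',\emptyset)$, the $G_i$ can be replaced by diagrams with $\operatorname{poly}(m)$ blocks.*

**Proof.** Keep the $N_i$ and the diagrams $Z$, and choose reduced $G_i$ with the least total number of $P$ blocks.

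The manifold $M$ has $O(m)$ prime summands and first Betti number $O(m)$. Its summands contain at most $O(m)$ disjoint non-parallel incompressible tori [Ma]. By admissibility, the graphs of $G_i$ and $Z\cup G^+$ have cycle rank $O(m)$, and $G_i$ has $O(m)$ components.

Call an edge that is a JSJ torus a *wall*. A *segment* is a connected union of JSJ pieces, without terminals, which either is bounded by one wall, or is bounded by two walls and contains at least two pieces. We first show that $G_i$ has at most $\operatorname{poly}(m)$ disjoint segments.

*Step 1: one step of the chain.* Reduce $\Gamma=Z\cup G^+$. The result $\Gamma'$ is homeomorphic to $G^-$, so it has the same segments.

Call an edge *new* unless it is an unaltered edge between two blocks of $G^+$. Initially there are $O(m)$ new edges. Every reduction occurs at a new edge, because $G^+$ is reduced.

The reductions R1, R2 and R3 change the Euler characteristic of the graph by $0$, $1$ and $-1$, respectively. They change the number of new edges by at most these same signed amounts. The Euler characteristic starts above $-O(m)$ and ends below $O(m)$. So $\Gamma'$ has $O(m)$ new edges.

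Whether an edge is a wall depends only on the two adjacent units. Hence, in a disjoint family of segments of $G^-$, all but $O(m)$ *persist*: they are segments of $G^+$ that the reductions leave untouched.

For the other direction, note that each $P$ which is removed has an *entry* torus, at which the solid torus was attached. The corresponding edge of $\Gamma$ is either new from the start, or leads to a $P$ removed earlier. The entry edges thus form a forest on the removed $P$ blocks, with $O(m)$ roots.

Call an edge of $\Gamma$ *exceptional* if it is new, if it joins two removed $P$ blocks without belonging to the forest, or if it joins a removed $P$ to a surviving one. There are $O(m)$ of each kind. For the second kind this follows from the bound on the cycle rank, and for the third from the count of new edges in $\Gamma'$.

Let $X$ be a segment of $G^+$ with no exceptional edge within distance two. Either it persists, or all its $P$ blocks are removed. In the second case the forest enters $X$ through exactly one wall, and leaves through the other if there is one.

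So, after sphere moves away from $X$, a solid torus $V$ is attached to $X$. The union $X\cup V$ is then either a closed summand of $M$, or the connected sum of a solid torus with such a summand. For all but $O(m)$ members of a disjoint family, that summand is $S^3$. We then say that $X$ is *consumed*.

*Step 2: replacing a segment.* Suppose that some $G_i$ has more than $Cm^2$ disjoint segments. Follow them in both directions along the chain. Both ends of the chain are empty, so some segment $X$ persists over an interval of indices and is consumed at both ends of this interval.

Over this interval, the complement of $X$ in $N_j\cup G_j$ is constant up to $\sim$. A boundary torus has at most one compressing slope. So if both consumptions enter through the same wall, they fill it along the same slope.

We claim that there is an $X'$, with the same boundary and fewer $P$ blocks, for which both fillings give the same results relative to the boundary. There are three cases.

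- If $X$ has one wall, take a solid torus whose filling is $S^3$.
- If $X$ has two walls and is entered twice through the same one, take an edge which sends the filling slope to the resulting meridian.
- If $X$ is entered through different walls, let $V_1$ and $V_2$ be the two filling solid tori. Both have solid torus complements in $L=X\cup V_1\cup V_2$. The Heegaard torus of $L$ is unique up to isotopy, by [BO] and by Waldhausen's theorem for $S^3$ and $S^2\times S^1$. So $V_2$ is isotopic to a thin neighbourhood $V_2'$ of either a parallel of the core of $V_1$, or the core of the complement of $V_1$. Take $X'=L\setminus(V_1\cup V_2')$. It needs at most one $P$.

Replace $X$ by $X'$ throughout the interval. All the relations $G^-\sim Z\cup G^+$ are preserved. The manifolds $N_j\cup G_j$ do not change, because the complement of $X$ has one of the filling solid tori as a connected summand. This contradicts minimality.

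*Step 3: counting.* The JSJ graph of $G_i$ now has polynomially many leaves, components and independent cycles, and its unbranched paths have polynomial length. So it has $\operatorname{poly}(m)$ edges.

It remains to bound the sum $k$ of the genus and the number of singular fibres of a Seifert piece. Fill each of its boundary tori that compresses in its complement in $N_i\cup G_i$, along the compressing slope.

If one of these slopes is the fibre, we obtain at least $k$ prime summands of $M$. Otherwise we obtain at least $k-3$ disjoint non-parallel incompressible tori in a summand. In both cases $k=O(m)$. $\square$

By Lemmas 7.1 and 7.2, we can pass from $T$ to $T'$ through admissible manifolds by $\operatorname{poly}(m)$ *operations*. Each is a twist, an exchange, or a passage between $N^+$ and $N^-\cup Z$. The labels and exponents may still be enormous. We shorten them by the method of solving quadratic equations with surfaces, which goes back to Culler [Cu].

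**Lemma 7.3.** *The same sequence of operations, on the same oriented blocks and graphs, can be carried out with exponents and label lengths bounded by $\operatorname{poly}(m)$.*

**Proof.** Regard all labels and exponents as unknowns. Each operation imposes equations which say that an old product of matrices equals a new one. Their constants have total length $\operatorname{poly}(m)$. Each label occurs exactly twice, once when its edge is created and once when it is destroyed. Each exponent occurs at most twice.

Take a polygon for each equation, and glue the two sides belonging to each label. After inserting sides labelled by the identity, we obtain a compact surface $F$ with all corners on its boundary. The labels correspond to disjoint arcs in $F$. The boundary sides carry constants or powers of $J$, and we call the latter *twist sides*.

A solution is a flat torus bundle over $F$, trivialized at the corners, with these boundary holonomies. Its total space is oriented, since over each polygon it is a piece of the oriented 3-manifold times an interval of time. Our modifications will preserve this orientation. They therefore preserve the determinant of every label.

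The group $GL_2(\mathbb Z)$ acts properly and cocompactly on the tree dual to the Farey tessellation. The matrix $J$ translates a line of this tree by one edge, and distinct translates of this line share at most one edge.

Take a section of the associated bundle of trees which equals a fixed vertex of this line at every corner, and is geodesic along the boundary sides. Make it transverse to the midpoints of edges. The preimage of the midpoints is a system of disjoint arcs and circles in $F$.

*Step 1: exponents.* No arc is parallel into a single side, since the section is geodesic there. So the arcs fall into $\operatorname{poly}(m)$ parallel families. Call a family *wide* if it has at least two arcs and both its ends lie on twist sides. All other families together contain $\operatorname{poly}(m)$ arcs.

Along a wide family, the lines belonging to the two twist sides share two edges. They therefore coincide, and the corresponding conjugates of $J^{\pm1}$ are equal. Cutting the bundle along an arc of the family and regluing by a power of this matrix changes the exponents exactly as changing the width of the family would. So the widths may be replaced by arbitrary integers.

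The only constraint is that the two occurrences of each exponent agree. This is an integer system $Bx=y$ with $\|y\|_1\le\operatorname{poly}(m)$, in which each column of $B$ has $\ell^1$-norm at most 2. It is solvable.

View $B$ as the incidence matrix of a signed graph, and eliminate along a spanning tree of each component. One equation remains in each component, with coefficients in $\{0,\pm1,\pm2\}$. Solve it with at most one non-zero unknown, and substitute back. This gives a solution with entries at most $3\|y\|_1$. The exponents are now polynomial, and we fix them.

*Step 2: labels.* Among solutions with these exponents, choose a solution and a section with the fewest circles. There are $\operatorname{poly}(m)$ arcs, and no circle bounds a disc.

The stabilizer of a midpoint is finite. So there are only boundedly many isomorphism types for the oriented bundle and the section near a circle. In a long parallel family, two circles have the same type, and we could remove the annulus between them and reglue. Hence there are $\operatorname{poly}(m)$ circles.

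We now have two systems of $\operatorname{poly}(m)$ disjoint curves on $F$: the one just described, and the arcs belonging to the labels. By [MSTW], for any two systems of $p$ and $q$ disjoint curves on a compact surface, a homeomorphism fixing the boundary moves one so that it crosses the other $O((p+q)^4)$ times.

Move the bundle and the section by such a homeomorphism. Each label of the new solution moves the base vertex of the tree a polynomial distance. It therefore has polynomial word length. $\square$

## 8. CONCLUSION OF THE PROOF

**Proof of Proposition 3.1.** By section 4, after polynomially many moves we may assume that $T$ and $T'$ are uniform triangulations for two initial metrics of volume at most $n=\operatorname{poly}(t+t')$. They are then the pairs of the slices at time $s_0$ of the two flows.

Choose a very late slice of each flow. These two slices are adjacent, by Theorem 2.1(a) and (d), uniqueness of the prime and JSJ decompositions, and Mostow–Prasad rigidity. We need no bound on how late they are.

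By (2), the times that are not quiet are covered by $O(n^{A'+1})$ unit intervals. By Lemma 2.2 and Theorem 2.1(a), slices whose times differ by less than a universal constant are adjacent. So each of these unit intervals is crossed in boundedly many steps.

The remaining times form $O(n^{A'+1})$ quiet intervals. By Proposition 6.5, each is crossed in $O(n)$ steps.

The two initial slices are thus joined by $\operatorname{poly}(n)$ slices, with consecutive ones adjacent. Proposition 5.2 gives the chain. $\square$

**Proof of Proposition 3.2.** Take the sequence of operations given by Lemma 7.3. Its manifolds are still admissible. Indeed, $b_1$ changes only at a sphere move along a non-separating sphere, or at its inverse. Whether the sphere separates is determined by the numbers of components, and these do not depend on the labels.

All the triangulations now have polynomial size. An exchange costs boundedly many Pachner moves, sphere moves and their inverses. A twist with exponent $k$ is a sequence of $|k|$ bounded replacements.

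The group $GL_2(\mathbb Z)$ is virtually free, so two words for the same label differ by linearly many applications of finitely many relations. Each application is a bounded replacement.

So $T$ and $T'$ are joined, through admissible manifolds, by $\operatorname{poly}(m)$ Pachner moves, sphere moves and inverse sphere moves. Lemma 4.2 removes the sphere moves. $\square$

This proves Theorem 1.2.

## REFERENCES

[Ba] R. Bamler, *Long-time behavior of 3-dimensional Ricci flow, A: Generalizations of Perelman's long-time estimates*, Geom. Topol. 22 (2018); arXiv:1411.6655.

[BO] F. Bonahon, J.-P. Otal, *Scindements de Heegaard des espaces lenticulaires*, Ann. Sci. École Norm. Sup. 16 (1983).

[Bo] B. Bowditch, *Bilipschitz triangulations of riemannian manifolds*, preprint.

[Bu] B. Burton, *The Pachner graph and the simplification of 3-sphere triangulations*, arXiv:1011.4169.

[Ca] M. R. Casali, *A note about bistellar operations on PL-manifolds with boundary*, Geom. Dedicata 56 (1995).

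[CGT] J. Cheeger, M. Gromov, M. Taylor, *Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds*, J. Differential Geom. 17 (1982).

[CMS] J. Cheeger, W. Müller, R. Schrader, *On the curvature of piecewise flat spaces*, Comm. Math. Phys. 92 (1984).

[Cu] M. Culler, *Using surfaces to solve equations in free groups*, Topology 20 (1981).

[HJ] U. Hamenstädt, F. Jäckel, *Stability of Einstein metrics and effective hyperbolization in large Hempel distance*, arXiv:2206.10438.

[KP] T. Kalelkar, A. Phanse, *An upper bound on Pachner moves relating geometric triangulations*, arXiv:1902.02163.

[Ki] S. King, *How to make a triangulation of $S^3$ polytopal*, Trans. Amer. Math. Soc. 356 (2004).

[KL1] B. Kleiner, J. Lott, *Notes on Perelman's papers*, Geom. Topol. 12 (2008).

[KL2] B. Kleiner, J. Lott, *Locally collapsed 3-manifolds*, Astérisque 365 (2014).

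[Ku] G. Kuperberg, *Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization*, Pacific J. Math. 301 (2019).

[La] M. Lackenby, *A polynomial upper bound on Reidemeister moves for each link type*, arXiv:2602.09923.

[MSTW] J. Matoušek, E. Sedgwick, M. Tancer, U. Wagner, *Untangling two systems of noncrossing curves*, Israel J. Math. 212 (2016); arXiv:1302.6475.

[Ma] S. Matveev, *Algorithmic topology and classification of 3-manifolds*, Springer, 2007.

[M1] A. Mijatović, *Simplifying triangulations of $S^3$*, Pacific J. Math. 208 (2003).

[M2] A. Mijatović, *Triangulations of Seifert fibred manifolds*, arXiv:math/0301246.

[M3] A. Mijatović, *Triangulations of fibre-free Haken 3-manifolds*, arXiv:math/0306116.

[MT] J. Morgan, G. Tian, *The geometrization conjecture*, Clay Mathematics Monographs 5, 2014.

[Mu] J. Munkres, *Elementary differential topology*, Princeton University Press, 1966.

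[Ne] W. Neumann, *A calculus for plumbing applied to the topology of complex surface singularities and degenerating complex curves*, Trans. Amer. Math. Soc. 268 (1981).

[Pa] U. Pachner, *P.L. homeomorphic manifolds are equivalent by elementary shellings*, European J. Combin. 12 (1991).

[Pe] G. Perelman, *Ricci flow with surgery on three-manifolds*, arXiv:math/0303109.

[SY] T. Shioya, T. Yamaguchi, *Volume collapsed three-manifolds with a lower curvature bound*, Math. Ann. 333 (2005).

[Wa] F. Waldhausen, *Eine Klasse von 3-dimensionalen Mannigfaltigkeiten I, II*, Invent. Math. 3, 4 (1967).
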